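\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{0mm}{2ex}{-0.6em}{\normalfont\normalsize}}
\makeatother
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\pp}{\subsubsection{}}
\newcommand{\proof}{\noindent{\tt Proof:}\ }
\newcommand{\hB}{\hspace*{\fill}$\square$\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
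\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Pic}{{\tt Pic}}
\newcommand{\Alb}{{\tt Alb}}
\newcommand{\alb}{{\tt alb}}
\newcommand{\Aut}{{\tt Aut}}
\newcommand{\Hom}{{\tt Hom}}
\newcommand{\HOM}{\underline{\tt HOM}}
\newcommand{\End}{{\tt End}}
\newcommand{\Ext}{{\tt Ext}}
\newcommand{\ch}{{\tt ch}}
\newcommand{\id}{{\tt id}}
\newcommand{\pr}{{\tt pr}}
\newcommand{\wh}{\widehat}

\title{$T$-duality and the Picard varieties\\ of derived equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Popa and Schnell conjectured that derived equivalent smooth projective varieties have derived equivalent Picard varieties. We settle this conjecture. By means of $T$-duality we realize every pair of isogenous abelian varieties as the Picard varieties of a derived equivalent pair. We then show that the conjecture holds in dimension $n$ and Kodaira dimension $\kappa$ if and only if $n\le 2$ or $\kappa\ge n-1$. It also holds for all varieties of maximal Albanese dimension.
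\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Picard varieties and derived equivalence}

\pp
By a variety we mean a smooth connected projective variety over $\C$. The line bundles on a variety $X$ which are algebraically equivalent to zero form an abelian variety $\Pic^0(X)$, the Picard variety. Its dual is the Albanese variety $\Alb(X)$.

Two varieties are derived equivalent, written $X\sim X'$, if their bounded derived categories of coherent sheaves are equivalent as $\C$-linear triangulated categories. In this case they have the same dimension and the same Kodaira dimension \cite{Hu}.

\pp
An abelian variety $C$ is derived equivalent to its dual $\wh C$ \cite{Mu}, but need not be isomorphic to it. So $\Pic^0(X)$ is not a derived invariant. Rouquier \cite{Ro} showed that the algebraic group $\Aut^0(X)\times\Pic^0(X)$ is one, and Popa and Schnell deduced the following.

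\begin{theorem}[\cite{PS1}]\label{ps}
If $X\sim X'$, then $\Pic^0(X)$ and $\Pic^0(X')$ are isogenous.
\end{theorem}

\pp
Derived equivalence of abelian varieties is much finer than isogeny. For instance, derived equivalent elliptic curves are isomorphic. Popa and Schnell expected that the finer relation holds.

\begin{conj}[\cite{PS1}]\label{conj}
If $X\sim X'$, then $\Pic^0(X)\sim\Pic^0(X')$.
\end{conj}

This is true for curves and for abelian varieties. It is also true if $\Aut^0(X)$ is affine, since then the Picard varieties are isomorphic \cite{PS1}. Pham \cite{Ph} verified it for surfaces, except for properly elliptic surfaces with constant $j$-invariant. We know of no earlier counterexample.

\subsection{Group stacks}

\pp
Bunke, Schick, Spitzweck and Thom \cite{BSST} describe topological $T$-duality by encoding a torus bundle in a Picard stack and passing to the dual stack. Their duality interchanges the two cohomology sheaves of a Picard stack: automorphisms become isomorphism classes of objects, and conversely. In particular the classifying stack $\cB G$ of a finite abelian group is dual to the character group $\wh G$. Our examples are algebraic analogues of $T$-dual torus bundles, and can be described in terms of this exchange. For its algebraic form we refer to Arinkin's appendix to \cite{DP} and to \cite{Bro}, \cite{DN}.

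\pp\label{introQ}
Suppose that $A:=\Aut^0(X)$ is an abelian variety. This is the case whenever $X$ is not uniruled. Then $A$ acts on $C:=\Alb(X)$ by translations, through a homomorphism $\nu:A\to C$ with finite kernel $G$. The torus bundle $X\to[X/A]$ is pulled back from the torus bundle $C\to\cQ$ over the Picard stack
$$\cQ:=[C/A]\ .$$
The automorphism group $H^{-1}(\cQ)$ is $G$. The dual of $\cQ$ is a subgroup $N\subseteq\Pic^0(X)$ whose group of components is $\wh G$.

\pp
Rouquier's group $A\times\Pic^0(X)$ thus contains both $G$ and $N$. We will see that a derived equivalence always respects the identity component of $N$, and that Conjecture \ref{conj} holds if it respects all of $N$. On the other hand, $T$-duality trades $G$ for $\wh G$, and this leads to counterexamples.

\subsection{The results}

\pp
Our first result says that Theorem \ref{ps} cannot be improved in any way which involves only the two Picard varieties.

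\begin{theorem}[\ref{allisog}]
Two abelian varieties are the Picard varieties of a pair of derived equivalent varieties if and only if they are isogenous.
\end{theorem}

The conjecture already fails for threefolds with trivial canonical bundle and irregularity one (Theorem \ref{three}).

\pp
In the positive direction we show that only the primes dividing $|G|$ can cause a failure (Theorem \ref{primes}), and we prove the following.

\begin{theorem}[\ref{gt}]
Conjecture \ref{conj} holds if the general fibre of the Albanese map of $X$ is of general type. In particular it holds if $X$ has maximal Albanese dimension.
\end{theorem}

Together these results locate the boundary between the true and the false cases. The next theorem includes the surfaces left open in \cite{Ph}.

\begin{theorem}[\ref{main}]
Conjecture \ref{conj} holds for all varieties of dimension $n$ and Kodaira dimension $\kappa$ if and only if $n\le2$ or $\kappa\ge n-1$.
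\end{theorem}

\pp
Dual abelian fibrations have been used before to show that certain invariants are not derived invariants. Schnell \cite{Sc} did this for the fundamental group, Addington \cite{Ad} for the Brauer group, and Addington and Bragg \cite{AB} for Hodge numbers in positive characteristic. Closest to Section \ref{sect} is Petrov's appendix to \cite{AB}, which also uses an abelian variety with a finite group action and its dual. What we add is the gluing construction \ref{gluedef}, which makes the coinvariants of the two actions differ by a prescribed isogeny.

The use of twisted pluricanonical sections and generic vanishing to control Rouquier's isomorphism goes back to Lombardi \cite{Lo} and to Caucci, Lombardi and Pareschi \cite{CP}, \cite{CLP}. In Section \ref{secr} we combine it with a quadratic form on Rouquier's group and with the splitting argument of Proposition \ref{crit}. The counterexamples in Section \ref{sect} can be read without Section \ref{secr}.

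\section{Abelian varieties and Picard stacks}

\subsection{Lattices}

\pp
For an abelian variety $A$ we set $\Gamma_A:=H_1(A;\Z)$. The space $\Gamma_A\otimes\R$ carries a complex structure $I$. A homomorphism of abelian varieties is the same as a homomorphism of lattices which commutes with $I$, and we denote both by the same letter.

We have $\Gamma_{\wh A}=\Hom(\Gamma_A,\Z)$, with the complex structure determined by $\langle I\xi,Ix\rangle=\langle\xi,x\rangle$. The dual $\wh f$ of a homomorphism $f$ is its transpose.

\pp
Let $\nu:A\to C$ be a homomorphism of abelian varieties.

\begin{ddd}
We equip the lattice of $A\times\wh C$ with the quadratic form
$$q_\nu(a,\xi):=\langle\xi,\nu a\rangle$$
and the bilinear form $(z,z')_\nu:=q_\nu(z+z')-q_\nu(z)-q_\nu(z')$. For $\nu=\id_C$ we write $q_C$ and $(\ ,\ )_C$.
\end{ddd}

These forms are $I$-invariant, and $(\ ,\ )_C$ is unimodular. We will use the following theorem of Orlov and Polishchuk.

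\begin{theorem}[\cite{Or}, \cite{Po}, see {\cite[Ch.~9]{Hu}}]\label{op}
Two abelian varieties $C,C'$ are derived equivalent if and only if there is an isomorphism $\Theta:C\times\wh C\to C'\times\wh{C'}$ with $q_{C'}\circ\Theta=q_C$.
\end{theorem}

\subsection{The dual of a quotient stack}

\pp
The dual of a Picard stack $\cQ$ on the fppf site of $\C$ is $\DD(\cQ):=\HOM(\cQ,\cB\Gm)$. For an abelian variety we have $\DD(A)=\wh A$ by the Barsotti--Weil formula. For a finite abelian group we have $\DD(\cB G)=\wh G:=\Hom(G,\C^*)$.

\pp
Assume that $\nu:A\to C$ has finite kernel $G$, and let $J$ be its cokernel. The Picard stack $\cQ:=[C/A]$ has $H^{-1}(\cQ)=G$ and $H^0(\cQ)=J$.

\begin{lem}\label{dualQ}
\begin{enumerate}
\item The map $\wh\nu:\wh C\to\wh A$ is surjective, and $\DD(\cQ)$ is its kernel $N$.
\item There is a natural exact sequence $0\to\wh J\to N\to\wh G\to0$.
\item The radical of $(\ ,\ )_\nu$ is $0\oplus\Gamma_{\wh J}$.
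\end{enumerate}
\end{lem}
\proof
A morphism of Picard stacks $\cQ\to\cB\Gm$ is a morphism $C\to\cB\Gm$ together with a trivialization over $A$. Such a trivialization is unique if it exists, because $\Hom(A,\Gm)=0$. Hence $\DD(\cQ)=\ker\wh\nu$.

Factor $\nu$ as $A\to A/G\hookrightarrow C$. The dual of the inclusion is surjective with kernel $\wh J$. The dual of the isogeny is surjective with kernel $\wh G$. This gives the rest of 1.\ and also 2.

Finally, $(a,\xi)$ lies in the radical if and only if $\nu a=0$ and $\wh\nu\xi=0$ in the respective lattices. Since $\nu$ is injective on lattices, this means $a=0$ and $\xi\in\Gamma_{\wh J}$.
\hB

\section{$T$-duality with finite monodromy}\label{sect}

\subsection{Gluing along a finite group}

\pp
Let $H$ be a finite group which acts on an abelian variety $P$ by group automorphisms. It acts on $\wh P$ by the inverses of the dual maps. We write
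$$P_H:=P\Big/\sum_{h\in H}(h-1)P$$
for the abelian variety of coinvariants.

The conditions that $P^H$ is finite and that $P_H=0$ are both equivalent to $(\Gamma_P\otimes\Q)^H=0$. They are therefore preserved by equivariant isogenies and by duality.

\begin{ddd}\label{gluedef}
A gluing datum $(A,T,G)$ consists of
\begin{enumerate}
\item an abelian variety $A$ with the trivial action of $H$,
\item an abelian variety $T$ with an action of $H$ such that $T^H$ is finite,
\item a finite group $G$ with embeddings into $A$ and into $T^H$.
\end{enumerate}
Its glued variety is $P:=(A\times T)/G$, where $G$ is embedded diagonally.
\end{ddd}

\begin{lem}\label{coinv}
We have $P_H\cong A/G$.
\end{lem}
\proof
The sequence $0\to T\to P\to A/G\to0$ is exact and equivariant. The action on $A/G$ is trivial, so $(h-1)P\subseteq T$ for all $h$. Since $T_H=0$, the subgroups $(h-1)T$ already generate $T$.
\hB

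\pp
Set $A_1:=A/G$ and $T_1:=T/G$. One can think of $P$ as the fibre product of $A_1$ and $T_1$ over $\cB G$. Its dual should then be obtained by gluing $\wh{A_1}$ and $\wh{T_1}$ along $\DD(\cB G)=\wh G$. The next lemma confirms this.

\begin{lem}\label{dualglue}
There is a gluing datum $(\wh{A_1},\wh{T_1},\wh G)$ whose glued variety is equivariantly isomorphic to $\wh P$. Moreover
$$(\wh P)_H\cong\wh A\ .$$
\end{lem}
\proof
Lemma \ref{dualQ} identifies $\wh G$ with the kernel of $\wh{A_1}\to\wh A$ and with the kernel of $\wh{T_1}\to\wh T$. By naturality $H$ acts trivially on the second kernel. We embed $\wh G$ into $\wh{A_1}$ by the first identification, and into $\wh{T_1}$ by the negative of the second. This is a gluing datum.

Consider the isogenies $A\times T\to P\to A_1\times T_1$. The elements of $\wh{A_1}\times\wh{T_1}$ which become trivial on $A\times T$ correspond to the characters of $G\times G$. Such an element is trivial on $P$ if and only if the character is trivial on the diagonal, that is, of the form $(\chi,\chi^{-1})$. Hence $\wh P=(\wh{A_1}\times\wh{T_1})/\wh G$. Lemma \ref{coinv} now gives $(\wh P)_H\cong\wh{A_1}/\wh G\cong\wh A$.
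\hB

\subsection{The dual torus bundles}

\pp\label{Wass}
Let $W$ be a variety with a faithful action of $H$ such that $H^0(W,\Omega^1)^H=0$. The stacks $[(P\times W)/H]$ and $[(\wh P\times W)/H]$ are dual torus bundles over $[W/H]$. We write $D^b_H$ for the equivariant derived category.

\begin{prop}\label{fm}
There is an equivalence $D^b_H(P\times W)\simeq D^b_H(\wh P\times W)$.
\end{prop}
\proof
The Poincar\'e bundle $\cP$ on $P\times\wh P$ is invariant under the diagonal action of $H$. A trivialization of its fibre at the origin singles out isomorphisms $h^*\cP\cong\cP$. By uniqueness they form a linearization.

The kernel $\cP\boxtimes\cO_{\Delta_W}$ is therefore linearized for the diagonal action. It defines an equivalence $D^b(P\times W)\simeq D^b(\wh P\times W)$ by \cite{Mu}. A diagonally linearized kernel of an equivalence induces an equivalence of the equivariant derived categories \cite[Lemma 5]{Pl}.
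\hB

\begin{lem}\label{albX}
If a variety $X$ is birational to $(P\times W)/H$, then $\Alb(X)\cong P_H$.
\end{lem}
\proof
Let $B$ be an abelian variety. Rational maps from a variety to $B$ are morphisms. So morphisms $X\to B$ correspond to $H$-invariant morphisms $P\times W\to B$.

By rigidity every morphism $P\times W\to B$ can be written uniquely as $(p,w)\mapsto f(p)+g(w)$ with a homomorphism $f$. By uniqueness it is invariant if and only if both $f$ and $g$ are invariant. An invariant $g$ pulls back all one-forms to zero by \ref{Wass}, so it is constant. Thus $\Hom(\Alb(X),B)\cong\Hom(P_H,B)$, naturally in $B$.
\hB

\subsection{Realization of isogenies}

\pp
We can now prove the converse of Theorem \ref{ps}.

\begin{theorem}\label{allisog}
For abelian varieties $B$ and $B'$ the following are equivalent.
\begin{enumerate}
\item $B$ and $B'$ are isogenous.
\item There are varieties $X\sim X'$ with $\Pic^0(X)\cong B$ and $\Pic^0(X')\cong B'$.
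\end{enumerate}
\end{theorem}
\proof
Theorem \ref{ps} shows that 2.\ implies 1. For the converse put $A:=B'$ and choose an isogeny $A\to\wh B$. Let $G$ be its kernel, and choose $m\ge2$ with $mG=0$. The group $H:=\Z/m\Z$ acts by cyclic permutations on
$$T:=\{(a_1,\dots,a_m)\in A^m\mid a_1+\dots+a_m=0\}\cong A^{m-1}\ .$$
Its fixed group is the diagonal copy of $A[m]$, which is finite and contains $G$. Let $P$ be the glued variety of $(A,T,G)$.

By the Godeaux--Serre construction \cite{Se} there is a simply connected surface $W$ on which $H$ acts freely. Then
$$X:=(P\times W)/H\ ,\qquad X':=(\wh P\times W)/H$$
are varieties, and $X\sim X'$ by Proposition \ref{fm}. Lemmas \ref{coinv}, \ref{dualglue} and \ref{albX} give $\Alb(X)\cong A/G\cong\wh B$ and $\Alb(X')\cong\wh A=\wh{B'}$.
\hB

\subsection{Examples of small dimension}

\pp\label{bkr}
To reach dimension three we allow fixed points and use the McKay correspondence \cite[Theorem 1.2]{BKR}. Let a finite group $H$ act faithfully on a threefold $M$, such that the stabilizer of each point acts on the tangent space with determinant one. Then the $H$-Hilbert scheme $X$ of $M$ is a projective crepant resolution of $M/H$, and $D^b(X)\simeq D^b_H(M)$.

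\begin{theorem}\label{three}
Let $E$ be an elliptic curve, $G\subset E$ a subgroup of order two, and $\kappa\in\{-\infty,0,1\}$. There are threefolds $X\sim X'$ of Kodaira dimension $\kappa$ with
$$\Pic^0(X)\cong E/G\ ,\qquad\Pic^0(X')\cong E\ .$$
For $\kappa=0$ they can be chosen with trivial canonical bundles.
\end{theorem}
\proof
Let $H:=\Z/2\Z$ act by $-1$ on a second elliptic curve $T$, and embed $G$ into $T^H=T[2]$. Let $P$ be the glued variety of $(E,T,G)$. Let $W$ be a double cover of $\mathbb P^1$ of genus $0$, $1$ or $2$, according as $\kappa=-\infty$, $0$ or $1$. The group $H$ acts on $W$ by the covering involution, and \ref{Wass} is satisfied.

At every fixed point in $P\times W$ or $\wh P\times W$ the involution has the eigenvalues $1,-1,-1$. Let $X$ and $X'$ be the crepant resolutions given by \ref{bkr}. Then $X\sim X'$ by Proposition \ref{fm}. Lemmas \ref{coinv}, \ref{dualglue} and \ref{albX} give the Albanese varieties $E/G$ and $\wh E$, and elliptic curves are self-dual.

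The quotient map of $P\times W$ is \'etale in codimension one, and the resolution is crepant. So the canonical ring of $X$ is the ring of $H$-invariants in the canonical ring of $P\times W$. It follows that $\kappa(X)=\kappa(W)=\kappa$. If $W$ has genus one, then the volume form of $P\times W$ is invariant and trivializes $\omega_X$. The same arguments apply to $X'$.
\hB

\begin{kor}\label{fail}
For every $n\ge3$ and $\kappa\in\{-\infty,0,\dots,n-2\}$, Conjecture \ref{conj} fails for a pair of varieties of dimension $n$ and Kodaira dimension $\kappa$.
\end{kor}
\proof
Let $Z$ be a product of $n-3$ curves of genus one or two, and put $B:=\Pic^0(Z)$. Choose $E$ with $\End(E)=\Z$ and $\Hom(E,B)=0$. This excludes only countably many curves. With $X,X'$ as in Theorem \ref{three} we have $X\times Z\sim X'\times Z$. Since $\kappa(Z)$ can be any of $0,\dots,n-3$, all the stated values of $\kappa$ occur.

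The two Picard varieties are $E/G\times B$ and $E\times B$. If they were derived equivalent, then Theorem \ref{op} would give
$$(E/G)^2\times B\times\wh B\cong E^2\times B\times\wh B\ .$$
Since $\Hom(E/G,B\times\wh B)=0$, this embeds $E/G$ into $E^2$. Because $\End(E)=\Z$, every elliptic subgroup of $E^2$ is the image of $x\mapsto(kx,lx)$ with coprime integers $k,l$, and so is isomorphic to $E$. Then $E\to E/G\cong E$ is an endomorphism of degree two, which is impossible.
\hB

\section{Rouquier's isomorphism}\label{secr}

\subsection{The quadratic form}

\pp\label{setup}
Let $X\sim X'$, and let $\cE\in D^b(X\times X')$ be the kernel of an equivalence. We let $(\phi,L)\in\Aut^0(X)\times\Pic^0(X)$ act on $D^b(X)$ by $\phi_*(L\otimes-)$. Conjugation by the equivalence gives Rouquier's isomorphism of algebraic groups
$$F:\Aut^0(X)\times\Pic^0(X)\to\Aut^0(X')\times\Pic^0(X')\ .$$
By \cite[Lemma 3.1]{PS1}, if $F(\phi,L)=(\phi',L')$, then
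\begin{equation}\label{semi}
(\phi\times\phi')^*\cE\otimes(L\boxtimes L'^{-1})\cong\cE\ .
\end{equation}

\pp\label{notation}
Until the end of Subsection \ref{subcrit} we assume that $A:=\Aut^0(X)$ is an abelian variety. Then so is $A':=\Aut^0(X')$, by the existence of $F$. The assumption holds if $X$ is not uniruled, since a non-trivial connected affine group of automorphisms covers $X$ by rational curves.

Let $\alb:X\to C$ be the Albanese map, and define $\nu:A\to C$ by $\alb(\phi x)=\alb(x)+\nu(\phi)$. The kernel $G$ of $\nu$ is finite by the theorem of Nishi and Matsumura (see \cite{Bri}). We define $J$ and $N$ as in Lemma \ref{dualQ}. The corresponding objects for $X'$ carry a prime. Thus $F$ is an isomorphism $A\times\wh C\to A'\times\wh{C'}$.

\pp
For abelian varieties $X$, $X'$ the next statement is part of Theorem \ref{op}. We include a proof of the general case.

\begin{prop}\label{isom}
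We have $q_{\nu'}\circ F=q_\nu$.
\end{prop}
\proof
Put $R:=A\times\wh C$ and $Y:=X\times X'$. For $r=(\phi,L)\in R$ write $F(r)=(\phi',L')$. We let $r$ act on $Y$ by $\phi\times\phi'$, and denote the action by $\rho:R\times Y\to Y$. The homomorphism $\lambda:R\to\Pic^0(Y)$, $r\mapsto L\boxtimes L'^{-1}$, is given by a line bundle $\cL$ on $R\times Y$. By (\ref{semi}) the perfect complexes
$$\cE_0:=\pr_Y^*\cE\ ,\qquad\cE_1:=\rho^*\cE\otimes\cL$$
have isomorphic restrictions to every $\{r\}\times Y$.

We first compare them globally. Since $\cE$ is the kernel of an equivalence, we have $\Ext^i(\cE,\cE)\cong\Ext^i(\cO_{\Delta_X},\cO_{\Delta_X})$. This is zero for $i<0$ and $\C$ for $i=0$. The derived fibres of the perfect complex
$$\cF:=R\pr_{R*}R\mathcal{H}om(\cE_0,\cE_1)$$
at closed points are all isomorphic to $R\Hom(\cE,\cE)$. As $R$ is reduced, the cohomology sheaves of $\cF$ are locally free and commute with base change. Hence $\tau_{\le0}\cF$ is a line bundle $U$ on $R$. The adjoint $\pr_R^*U\otimes\cE_0\to\cE_1$ of $U\to\cF$ is non-zero on every fibre $\{r\}\times Y$. It is therefore an isomorphism on every fibre, and hence an isomorphism.

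Now represent $\ell\in\Gamma_R$ by a homomorphism $S^1\to R$. We pull back to $S^1\times Y$, and let $\theta$ be the generator of $H^1(S^1;\Z)$. The circle action defines an operator $\iota$ on $H^*(Y;\Q)$ by
$$\rho^*v=v+\theta\,\iota(v)\ .$$
It is an odd derivation with $\iota^2=0$, and on $H^1$ it is the evaluation on an orbit. Furthermore $c_1(\cL)=\theta\xi$, where $\xi\in H^1(Y;\Z)=\Gamma_{\Pic^0(Y)}$ equals $\lambda(\ell)$ up to a sign convention. By the definitions of $\rho$ and $\lambda$ we get
$$\iota(\xi)=\pm\big(q_\nu(\ell)-q_{\nu'}(F\ell)\big)\ .$$

Let $v:=\ch(\cE)$. The bundle $U$ is topologically trivial on $S^1$. So the equality of Chern characters reads $(v+\theta\,\iota v)(1+\theta\xi)=v$, that is, $(\iota+\xi)v=0$. The square of the operator $\iota+\xi$ is multiplication by the number $\iota(\xi)$. We have $v\ne0$, because an equivalence induces an isomorphism in rational cohomology. Hence $\iota(\xi)=0$.
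\hB

\subsection{Equivalences which respect the dual stack}\label{subcrit}

\pp
Following \cite{CLP} we consider the subgroup of stable line bundles
$$S:=\{L\in\Pic^0(X)\mid F(\id,L)\in\{\id\}\times\Pic^0(X')\}\ .$$

\begin{lem}\label{stable}
\begin{enumerate}
\item The identity component $\wh J$ of $N$ is contained in $S$.
\item If $L\in\Pic^0(X)$ and $H^0(X,\omega_X^m\otimes L)\ne0$ for some $m\ge1$, then $L\in S$.
\end{enumerate}
\end{lem}
\proof
By Proposition \ref{isom} the map $F$ preserves the radicals of the bilinear forms. So 1.\ follows from Lemma \ref{dualQ}.

Assertion 2.\ is due to Lombardi \cite{Lo}, and we recall the argument. Let $F(\id,L)=(\phi',L')$. Conjugation by $\cE$ is an equivalence $D^b(X\times X)\simeq D^b(X'\times X')$ which respects composition of kernels and Serre functors. Hence
$$0\ne\Hom\big(\cO_{\Delta_X},\Delta_*(\omega_X^m\otimes L)\big)\cong\Hom\big(\cO_{\Delta_{X'}},(\id,\phi')_*(\omega_{X'}^m\otimes L')\big)\ .$$
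A non-zero subsheaf of a line bundle on the graph of $\phi'$ is supported on the whole graph. So the graph lies in the diagonal, and $\phi'=\id$.
\hB

\pp
The isomorphism $F$ need not extend to $C\times\wh C$. In the next proof we use it instead to embed $\wh C$ into $C'\times\wh{C'}$, and then construct an isotropic complement.

\begin{prop}\label{crit}
Let $e\ge1$ be an integer with $eN\subseteq S$. Then there is an isogeny
$$\Theta:C\times\wh C\to C'\times\wh{C'}\qquad\text{with}\qquad q_{C'}\circ\Theta=e^2q_C\ .$$
If $N\subseteq S$, then $\Pic^0(X)\sim\Pic^0(X')$.
\end{prop}
\proof
Let $u=(b,d):\wh C\to A'\times\wh{C'}$ and $w:A\to A'\times\wh{C'}$ be the restrictions of $F$ to the two factors. We compose them with $\nu'\times\id$ and obtain
$$i:\wh C\to C'\times\wh{C'}\ ,\qquad j:A\to C'\times\wh{C'}\ .$$
Since $q_{C'}\circ(\nu'\times\id)=q_{\nu'}$, Proposition \ref{isom} gives
\begin{equation}\label{ij}
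q_{C'}(i\xi)=0\ ,\qquad(ja,i\xi)_{C'}=\langle\xi,\nu a\rangle\qquad(a\in\Gamma_A,\ \xi\in\Gamma_{\wh C})\ .
\end{equation}

We first construct a homomorphism $r:C'\times\wh{C'}\to\wh C$ with $r\circ i=e$. Define $j^\dagger:C'\times\wh{C'}\to\wh A$ by $\langle j^\dagger z,a\rangle=(ja,z)_{C'}$. This is a homomorphism of abelian varieties because the form is $I$-invariant. By (\ref{ij}) we have $j^\dagger i=\wh\nu$.

The kernel of $b$ is $S$. By assumption $eb$ therefore vanishes on $N$, which is the kernel of the surjection $\wh\nu$. So there is $b_0:\wh A\to A'$ with $eb=b_0\wh\nu=b_0j^\dagger i$. We also have $d=\pr_{\wh{C'}}\circ i$. Hence $eu=r_0\circ i$ for $r_0:=(b_0j^\dagger,e\,\pr_{\wh{C'}})$. Since $\pr_{\wh C}\circ F^{-1}\circ u=\id$, we can take
$$r:=\pr_{\wh C}\circ F^{-1}\circ r_0\ .$$

The form $(\ ,\ )_{C'}$ is unimodular and $I$-invariant. So the formula $(sx,z)_{C'}=\langle rz,x\rangle$ defines a homomorphism $s=(s_1,s_2):C\to C'\times\wh{C'}$. We put $h:=\wh{s_1}\circ s_2:C\to\wh C$. Then
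$$(sx,i\xi)_{C'}=e\langle\xi,x\rangle\ ,\qquad q_{C'}(sx)=\langle hx,x\rangle\ .$$
For $\Theta(x,\xi):=e\,sx+i(\xi-hx)$ we obtain, using (\ref{ij}),
$$q_{C'}(\Theta(x,\xi))=e^2\langle hx,x\rangle+e^2\langle\xi-hx,x\rangle=e^2\langle\xi,x\rangle\ .$$
In particular $\Theta$ is injective on lattices. Since $\dim C=\dim C'$ by Theorem \ref{ps}, it is an isogeny.

If $N\subseteq S$, we can take $e=1$. Then $\Theta$ is an isometric embedding of unimodular lattices of equal rank, and so an isomorphism. Theorem \ref{op} gives $\wh C\sim C\sim C'\sim\wh{C'}$.
\hB

\begin{theorem}\label{primes}
Let $X\sim X'$, and assume that $\Aut^0(X)$ is an abelian variety. Let $e$ be the exponent of the kernel $G$ of $\Aut^0(X)\to\Alb(X)$. Then there is an isogeny $\Theta:C\times\wh C\to C'\times\wh{C'}$ with $q_{C'}\circ\Theta=e^2q_C$. If $G=0$, then $\Pic^0(X)\sim\Pic^0(X')$.
\end{theorem}
\proof
By Lemma \ref{dualQ} we have $N/\wh J\cong\wh G$. Hence $eN\subseteq\wh J\subseteq S$ by Lemma \ref{stable}, and Proposition \ref{crit} applies.
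\hB

\subsection{Albanese fibres of general type}

\pp
Let $x\in X$ be a very general point, and let $Z$ be the connected component through $x$ of the fibre of $\alb$. It is smooth. We say that the general Albanese fibre is of general type if $Z$ is of general type, where a point counts as being of general type.

\pp
Suppose that $A$ is an abelian variety, and let $f:X\to J$ be the composition of $\alb$ with $C\to J$. Let $V$ be the connected component through $x$ of the fibre of $f$. It is also smooth. The group $G$ acts on the fibres of $\alb$, and we let $K\subseteq G$ be the stabilizer of $Z$.

\begin{lem}\label{fibre}
The group $K$ acts faithfully on $Z$. The action map $A\times Z\to V$ is the quotient by the free action $k(a,z)=(a-k,kz)$ of $K$.
\end{lem}
\proof
No non-trivial element of the finite group $G$ fixes the very general point $x$. This gives the first assertion.

The map $\alb$ sends $f^{-1}(f(x))$ equivariantly onto the orbit $\alb(x)+\nu(A)\cong A/G$. Therefore
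$$f^{-1}(f(x))\cong\big(A\times\alb^{-1}(\alb(x))\big)/G\ .$$
The component of this space through $x$ is $(A\times Z)/K$.
\hB

\pp\label{gv}
We will use generic vanishing in the following form. If $g:Y\to J$ is a morphism from a variety to an abelian variety and $m\ge1$, then $g_*\omega_Y^m$ is a GV-sheaf \cite[Theorem 1.10]{PS2}. A direct summand of a GV-sheaf is again a GV-sheaf. For a non-zero GV-sheaf $\cF$ there is $M\in\wh J$ with $H^0(J,\cF\otimes M)\ne0$ \cite{Ha}.

\begin{prop}\label{sections}
Assume that the general Albanese fibre of $X$ is of general type. Then $A$ is an abelian variety, and every connected component of $N$ contains a line bundle $L$ with $H^0(X,\omega_X^m\otimes L)\ne0$ for some $m\ge1$.
\end{prop}
\proof
Rational curves are contracted by $\alb$. If $X$ were uniruled, then $Z$ would be uniruled too. So $X$ is not uniruled, and $A$ is an abelian variety by \ref{notation}.

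Fix a component of $N$. Since $\wh J$ is divisible, this component contains a torsion point $L_0$. We claim that
$$H^0(V,(\omega_X^m\otimes L_0)_{|V})\ne0$$
for some $m\ge1$.

The map $A\times Z\to V\to C$ factors over the projection to $A$, and $\wh\nu(L_0)=0$. Hence $L_0$ becomes trivial on $A\times Z$, and $(L_0)_{|V}$ is given by a character of $K$. Furthermore $(\omega_X)_{|V}\cong\omega_V$. Translations fix the volume form of $A$, so $\omega_V$ pulls back to $\pr_Z^*\omega_Z$ as a $K$-linearized bundle. By Lemma \ref{fibre} the space in question is therefore the $\chi$-eigenspace in $H^0(Z,\omega_Z^m)$, for a character $\chi$ of $K$ which does not depend on $m$.

Since $K$ acts faithfully on $Z$, the normal basis theorem provides a rational function $t\ne0$ on $Z$ which transforms by $\chi$. Since $\omega_Z$ is big, there are $m_0\ge1$ and $0\neq\sigma\in H^0(Z,\omega_Z^{m_0})$ such that $t\sigma$ is regular. Then $t\prod_{k\in K}k^*\sigma$ is a non-zero element of the $\chi$-eigenspace for $m=m_0|K|$. This proves the claim.

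As $x$ is very general, the formation of $f_*(\omega_X^m\otimes L_0)$ over $f(X)$ commutes with base change at $f(x)$ for all $m$. So for the $m$ just found the sheaf
$$\cF:=f_*(\omega_X^m\otimes L_0)$$
is non-zero. It is a direct summand of the direct image of $\omega_Y^m$, where $Y\to X$ is the cyclic \'etale cover defined by $L_0$. By \ref{gv} there is $M\in\wh J$ with $H^0(J,\cF\otimes M)\ne0$. The bundle $L:=L_0\otimes f^*M$ lies in the component of $L_0$ and has the required property.
\hB

\begin{theorem}\label{gt}
Let $X\sim X'$, and assume that the general Albanese fibre of $X$ is of general type. Then $\Pic^0(X)\sim\Pic^0(X')$.
\end{theorem}
\proof
By Lemma \ref{stable} and Proposition \ref{sections} the group $S$ contains $\wh J$ and meets every component of $N$. Hence $N\subseteq S$, and Proposition \ref{crit} applies.
\hB

\subsection{Dimension and Kodaira dimension}

\pp
It remains to compare the two kinds of results.

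\begin{theorem}\label{main}
Let $n\ge1$ and $\kappa\in\{-\infty,0,\dots,n\}$. Conjecture \ref{conj} holds for all varieties of dimension $n$ and Kodaira dimension $\kappa$ if and only if $n\le2$ or $\kappa\ge n-1$.
\end{theorem}
\proof
In all other cases the conjecture fails by Corollary \ref{fail}.

Let $X\sim X'$ with $\kappa(X)\ge n-1$. Then $X$ is not uniruled, so $A$ is an abelian variety. If $A=0$, then Theorem \ref{primes} applies. Suppose that $\dim A\ge1$. By Lemma \ref{fibre} we have $\kappa(V)=\kappa(Z)$ and $\dim V=\dim A+\dim Z$. Iitaka's easy addition inequality for the Stein factorization of $f$ gives
$$n-1\le\kappa(X)\le\kappa(V)+n-\dim V\le\kappa(Z)+n-1-\dim Z\ .$$
So $Z$ is of general type, and Theorem \ref{gt} applies.

We are left with $\mathbb P^1$ and with surfaces of Kodaira dimension at most zero. By Theorem \ref{ps} we may assume that $\Pic^0(X)\ne0$, and we may also assume that $X\not\cong X'$. By \cite{BM} and \cite{Ka}, a surface with a non-isomorphic derived partner is a K3 surface, an abelian surface, or a relatively minimal elliptic surface of non-zero Kodaira dimension. Under our assumptions $X$ is thus an abelian surface or a $\mathbb P^1$-bundle over an elliptic curve $E$.

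The first case is covered by Theorem \ref{gt}. In the second case every derived partner of $X$ is a $\mathbb P^1$-bundle over the same curve $E$ \cite[Theorem 1.1]{Ue}. Hence both Picard varieties are isomorphic to $E$.
\hB

\end{document}
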